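\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[a4paper, total={6in,9in}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\title{\sc Finite-Time Blow-Up in the Critical Generalized Korteweg--de Vries--Burgers Equation}
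\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that viscosity does not prevent blow-up in the mass-critical generalized Korteweg--de Vries equation. For every viscosity $\nu>0$, on the line and on the circle, an open set of initial data leads to a singularity in finite time, with gradient growing like $(T-t)^{-2/5}$. The mass of these data can be arbitrarily close to that of the soliton, below which all solutions are global. The singularity is a soliton that is amplified without bound while it crosses a negative background. Viscosity competes with the amplification at leading order. It stops the collapse if the depth of the background is less than $(2\pi\nu/\sqrt3)^{1/2}$, and this constant is sharp. We also exhibit data that pass from blow-up to global existence in an arbitrarily narrow window around an explicit critical viscosity.
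\end{abstract}

\section{Introduction}

Our subject is the generalized Korteweg--de Vries--Burgers equation
\begin{equation}\label{eq:main}
u_t=-\partial_x^3u-\partial_x(u^5)+\nu\partial_x^2u,
\end{equation}
in which $u$ is real-valued, $\nu>0$ is the viscosity, and $x$ belongs to $\Omega=\R$ or $\Omega=\T=\R/\mathbb Z$. We want to decide whether smooth solutions remain smooth.

A Burgers term is the classical way to include losses in models for long waves \cite{OS}. Without dispersion, \eqref{eq:main} is a viscous conservation law, whose solutions are global by the maximum principle. Dispersion destroys this principle, but it preserves the dissipation law
\begin{equation}\label{eq:diss}
\|u(t)\|_{L^2}^2+2\nu\int_0^t\|u_x(t')\|_{L^2}^2\d t'=\|u(0)\|_{L^2}^2 .
\end{equation}
Without viscosity, \eqref{eq:main} is the mass-critical generalized KdV (gKdV) equation. It conserves the mass $\|u\|_{L^2}^2$ and the Hamiltonian $\cH[u]=\int\frac12u_x^2-\frac16u^6\d x$, and on $\R$ it has the solitons
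\[
\lambda^{-1/2}Q\big((x-\lambda^{-2}t)/\lambda\big),\qquad Q(y)=3^{1/4}\sech^{1/2}(2y),\qquad\lambda>0 .
\]
The profile satisfies $Q''+Q^5=Q$, $\cH[Q]=0$ and $\|Q'\|_{L^2}^2=\sqrt3\pi/4$. Two constants appear throughout the paper:
\begin{equation}\label{eq:const}
m=\tfrac12\int_\R Q\d y,\qquad A_\nu=\Big(\tfrac83\nu\|Q'\|_{L^2}^2\Big)^{1/2}=\Big(\frac{2\pi\nu}{\sqrt3}\Big)^{1/2}.
\end{equation}

We place a narrow soliton on a background $g$ by prescribing
\begin{equation}\label{eq:data}
u(0,x)=(\eps^{-1/2}+\kappa)Q_\eps(x)+g(x),\qquad 0<\eps\ll1 .
\end{equation}
Here $Q_\eps(x)=Q(x/\eps)$ on $\R$, and $Q_\eps$ is the periodization of this function on $\T$. Let $\lambda$ be the width of the soliton, $f$ the value of $u$ just ahead of it, and $Y$ the value just behind it. In a suitable slow time $\tau$, and for constant $f=-A$, the leading-order dynamics turn out to be
\begin{equation}\label{eq:formal}
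Y_\tau=-\tfrac32\big(Y^2-A^2+A_\nu^2\big),\qquad (\log\lambda)_\tau=-(Y+A).
\end{equation}
For $A>A_\nu$, the first equation has a stable equilibrium, at which $\lambda$ tends to zero. This equilibrium disappears in a saddle-node bifurcation at $A=A_\nu$. We justify this picture all the way to the singular time.

\subsection*{Blow-up and dissipation}

Whether dissipation prevents singularities in $u_t+u^pu_x+u_{xxx}=\nu u_{xx}$ was investigated by Bona, Dougalis, Karakashian and McKinney \cite{BDKM} in the periodic setting. Solutions are global for $p<4$, and also for $p\ge4$ if the dissipation is large in relation to the data \cite{BDKM,Garnier}. The computations in these papers indicate that blow-up persists below a critical amount of dissipation. To our knowledge, blow-up has not been proved for any $p$ when $\nu>0$. Up to a normalization, \eqref{eq:main} is the first case left open, $p=4$.

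For $\nu=0$ and $\Omega=\R$, blow-up was established by Merle \cite{Merle} and by Martel and Merle \cite{MM02}. Martel, Merle and Rapha\"el \cite{MMR1} identified a stable regime with $\|u_x\|_{L^2}\sim(T-t)^{-1}$, and every exponent above $1/2$ is now known to occur \cite{MMR3,Manatova}. None of these rates is possible for $\nu>0$, since they all violate \eqref{eq:diss}. The work closest to ours is that of Martel and Pilod, who discovered inviscid solutions with the exponent $2/5$ \cite{MP1}, and later with the exponents in $(3/7,1/2)$ \cite{MP2}. The idea that a nonzero background produces the exponent $2/5$ is theirs. Their solutions are built by solving backwards from the singular time, which cannot be done for \eqref{eq:main}. Inviscid blow-up for slightly supercritical powers was obtained by Koch \cite{Koch} and Lan \cite{Lan}.

Our main result answers the question for $p=4$. We write $\cX=H^1(\R)$ if $\Omega=\R$ and $\cX=H^{40}(\T)$ if $\Omega=\T$.

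\begin{theorem}[See Section \ref{sec:proof}]\label{thm:main}
Pick $\nu>0$, $\kappa\in\R$ and $g\in\cX$, and set $A=-g(0)$. Let $u$ solve \eqref{eq:main} with \eqref{eq:data}, and let $T$ be its maximal time of existence.
\begin{enumerate}
\item Suppose that $A>A_\nu$ and $4\kappa\|Q\|_{L^2}^2>7mA$. Then $T<\infty$ for all sufficiently small $\eps$, and
\begin{equation}\label{eq:rate}
\lim_{t\uparrow T}(T-t)^{2/5}\|u_x(t)\|_{L^2}=\|Q'\|_{L^2}\bigg(\frac{2m}{5\big(A_T+\sqrt{A_T^2-A_\nu^2}\,\big)}\bigg)^{2/5}
\end{equation}
for some $A_T=A+O(\eps^{1/6})$. There are a width $\lambda(t)\to0$ and a convergent position $\xi(t)$ for which $v(t,y)=\lambda^{1/2}u(t,\xi+\lambda y)-Q(y)$ satisfies
\[
\|v(t)\|_{L^\infty}+\|v_y(t)\|_{L^2}\to0\quad\text{as }t\uparrow T.
\]
On $\T$, these norms are taken over $|\xi+\lambda y|<\frac12$. The required smallness of $\eps$ is uniform on an $\cX$-neighbourhood of $g$.
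\item Suppose that $|A|<A_\nu$ and pick $B>1$. For all sufficiently small $\eps$, there is a time $t_1<T$ with $t_1=O(\eps^{5/2})$ at which $\|u_x(t_1)\|_{L^2}\le B^{-1}\|u_x(0)\|_{L^2}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:mass}
Pick $\nu>0$. Every $H^1$-solution of \eqref{eq:main} with $\|u(0)\|_{L^2}<\|Q\|_{L^2}$ is global. For each $\mu>\|Q\|_{L^2}$, there is a nonempty open subset of $\cX$ whose elements satisfy $\|u(0)\|_{L^2}<\mu$ and lead to blow-up in finite time. In particular, there are such data in $C_c^\infty(\Omega)$.
\end{corollary}

For suitable data, the bifurcation in \eqref{eq:formal} separates blow-up from global existence. This gives a critical viscosity of the kind sought in \cite{BDKM}.

\begin{theorem}[See Section \ref{sec:proof}]\label{thm:crit}
Pick $A>0$ and $\vartheta\in(0,\frac1{100})$, and set $\nu_c=\sqrt3A^2/(2\pi)$. There is a smooth initial condition of the form \eqref{eq:data}, with $\min g=-A$ and independent of $\nu$, for which the solution of \eqref{eq:main}
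\begin{enumerate}
\item blows up in finite time if $0<\nu\le(1-\vartheta)\nu_c$;
\item is global if $(1+\vartheta)\nu_c\le\nu\le\frac{101}{100}\nu_c$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item At the scale $\lambda$, the viscous term is smaller than the dispersive term by a factor $\nu\lambda$. It is nevertheless not a perturbation, because the mass flux that feeds the soliton is also of size $\lambda$. This is why $\nu$ appears in \eqref{eq:rate}.
\item Item 2 of Theorem \ref{thm:main} states that the soliton spreads out. It makes no assertion about later times.
\item We have not optimized the index $40$ or the factor $\frac{101}{100}$. The powers $p>4$ are not treated here.
\end{enumerate}
\end{remarks}

\subsection*{Approach}

We start from the method by which Westdorp and Hupkes \cite{WH} follow a forced KdV soliton through large changes in amplitude. They rescale the solution by its current width, so that the weighted semigroup estimates of Pego and Weinstein \cite{PW} are needed for one soliton only. The rescaling creates a term $y\partial_yv$ that no fixed weight controls, and they absorb it by letting the weight depend on time. The unweighted norm is recovered from the evolution of a non-conserved energy.

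In \cite{WH}, the exponent of the weight drifts by an amount that is tied to the total variation of $\log\lambda$. That variation is infinite here. We therefore keep the exponent fixed and let the \emph{support} of the weight depend on time: the weight is $e^{ay}$ on a window of length $O(\log(1/\lambda))$. On this window, $y\partial_y$ costs only a logarithm. At the left edge, the weight is so small that the energy bound suffices. At the right edge, we use the one-sided smoothing of Kato \cite{Kato}, in the form of an almost monotone local energy as in \cite{MMR1,Lan}, to show that the background ahead of the soliton hardly changes. Since the equilibrium in \eqref{eq:formal} attracts, a first-order description of the remainder closes the argument forward in time.

\subsection*{Outline}

Section \ref{sec:mod} sets up the rescaled frame and the modulation equations, and Section \ref{sec:lin} proves the linear estimate at the critical power. We control the remainder near the soliton in Section \ref{sec:weighted}, its unweighted norm in Section \ref{sec:energy}, and the background in Section \ref{sec:ahead}. The main results are proved in Section \ref{sec:proof}. Appendix \ref{app:torus} contains the one additional estimate that the circle requires.

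\section{Modulation system}\label{sec:mod}

In this section, we introduce our decomposition and the conditions under which we study it. The following setting allows the background to vary on the scale $\eps^{1/2}$, which is needed for Theorem \ref{thm:crit}.

\begin{itemize}
\item[\textbf{S1}] \textit{We have $K\ge1$, $0<\nu\le K$ and $|\kappa|\le K$. The initial condition is \eqref{eq:data}, where
\[
\|g\|_{L^2}+\|g\|_{L^\infty}+\eps^{1/4}\|g_x\|_{L^2}\le K .
\]
If $\Omega=\T$, then also $\eps^{40}\|g\|_{H^{40}(\T)}+\|g\|_{H^{40}(1/10,\,9/10)}\le K$.}
\end{itemize}

\begin{lemma}\label{lem:lwp}
Let $n\ge1$ be an integer and $u(0)\in H^n(\Omega)$. Then \eqref{eq:main} has a unique maximal solution $u\in C([0,T),H^n)$, which is smooth on $(0,T)$ with values in every $H^j$. If $T<\infty$, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
The semigroup generated by $-\partial_x^3+\nu\partial_x^2$ maps $H^{j-1}$ to $H^j$ with norm at most $1+(\nu t)^{-1/2}$, while $\|u^5\|_{H^j}\le C_j\|u\|_{L^\infty}^4\|u\|_{H^j}$. The usual contraction argument for semilinear parabolic equations therefore applies. The $L^2$-norm stays bounded by \eqref{eq:diss}.
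\end{proof}

\subsection*{Profiles}

We write $\la\cdot,\cdot\ra$ for the $L^2$-pairing and set
\[
\cL=-\partial_y^2+1-5Q^4,\qquad \cA=\partial_y\cL,\qquad \Lambda=\tfrac12+y\partial_y .
\]
One has $\cL Q'=0$, $\cL\Lambda Q=-2Q$, $\la\Lambda Q,Q\ra=0$ and $\int\Lambda Q=-m$. By \cite[Proposition 2.2]{MMR1} and \cite[Section 2.1]{MP1}, there are smooth bounded functions $P$ and $R$ with
\begin{equation}\label{eq:PR}
\begin{aligned}
&\cA P=\Lambda Q,\qquad P(-\infty)=m,\qquad P(+\infty)=0,\qquad \la P,Q\ra=\tfrac14m^2,\\
&\cL R=1,\qquad R(\pm\infty)=1 .
\end{aligned}
\end{equation}
The limits are approached at the rate $O(e^{-|y|/2})$, together with all derivatives. It follows that $\cA R=0$ and $\la R,Q\ra=-\frac12\la\cL R,\Lambda Q\ra=\frac12m$. The next identity measures the mass flux through the soliton.

\begin{lemma}\label{lem:flux}
For $p,h\in\R$, the function $V=pP+hR$ satisfies
\[
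p\la V,\Lambda Q\ra+10\la Q^3Q',V^2\ra=-2p\la V,Q\ra .
\]
\end{lemma}

\begin{proof}
Multiplying $\cA V=p\Lambda Q$ by $V$ and integrating gives
\[
p\la V,\Lambda Q\ra=\tfrac12\big(h^2-(h+mp)^2\big)-10\la Q^3Q',V^2\ra .
\]
The first term on the right equals $-2p(\frac14m^2p+\frac12mh)=-2p\la V,Q\ra$.
\end{proof}

Applying $\cA^2$, $\cA$ and $\cL$ in turn shows that $P,\Lambda Q,R,Q'$ are linearly independent on $(-1,1)$. We may hence fix $\rho_1,\rho_2\in C_c^\infty(-1,1)$, both orthogonal to $P$ and $R$, with
\[
\la\Lambda Q,\rho_1\ra=\la Q',\rho_2\ra=1,\qquad\la\Lambda Q,\rho_2\ra=\la Q',\rho_1\ra=0 .
\]
We also fix a nonnegative $\rho_0\in C_c^\infty(0,1)$ with integral one.

\subsection*{Decomposition}

We introduce
\begin{equation}\label{eq:dec}
w=\lambda^{1/2}u(t,\xi+\lambda y)=Q+v,\qquad s=s_0+\int_0^t\lambda^{-3}\d t',\qquad s_0=\eps^{-1/2},
\end{equation}
where $\lambda(t)$ and $\xi(t)$ are determined by
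\begin{equation}\label{eq:orth}
\la v,\rho_1\ra=\la v,\rho_2\ra=0 .
\end{equation}
The implicit function theorem provides such $C^1$-parameters as long as $v$ is small in $L^2(-1,1)$. We regard all quantities as functions of $t$ or of $s$, as convenient. The variable $y$ ranges over $I=\R$ if $\Omega=\R$, and over $I=\{y:|\xi+\lambda y|<\frac12\}$ if $\Omega=\T$. Norms and integrals involving $v$ or $w$ are taken over $I$ unless stated otherwise. With
\[
b=-\lambda_s/\lambda,\qquad\theta=\xi_s/\lambda-1,\qquad F=(Q+v)^5-Q^5-5Q^4v,
\]
equation \eqref{eq:main} takes the equivalent forms
\begin{align}
w_s&=-\partial_y(w_{yy}-w+w^5)-b\Lambda w+\theta w_y+\nu\lambda w_{yy},\label{eq:w}\\
v_s&=\cA v-b\Lambda(Q+v)+\theta\partial_y(Q+v)-F_y+\nu\lambda w_{yy}.\label{eq:v}
\end{align}

To define the time-dependent weight, we fix
\[
\delta=\tfrac1{100},\qquad a=\tfrac{\delta}{64},\qquad \ell=\ell(s)=32\log s,\qquad\Sigma=[-401\ell,2\ell].
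\]
Let $\chi=\chi_0(y/\ell)$, where $\chi_0\in C_c^\infty(-401,2)$ takes values in $[0,1]$ and equals one on $[-400,1]$. These choices ensure that
\begin{equation}\label{eq:edges}
e^{ay}\le s^{\delta}\quad\text{for }y\le2\ell,\qquad e^{ay}\le s^{-2}\quad\text{for }y\le-400\ell .
\end{equation}
We use the norms $\|\phi\|_{H^j_a}=\|e^{ay}\phi\|_{H^j(\R)}$, with $L^2_a=H^0_a$, and $\|\phi\|_{\loc}=\|e^{-|y|/4}\phi\|_{L^2(I)}$. The background level $h$, the localized remainder $z$, and the quantity $N$, which measures excess mass, are given by
\[
h=\int w(s,\ell+y)\rho_0(y)\d y,\qquad z=\chi\,(v-hR),\qquad N=\la v,\chi Q\ra .
\]
We normalize $h$ and $N$ by writing
\[
f=\lambda^{-1/2}h,\qquad q=\tfrac4m\lambda^{-1/2}N .
\]
The variable $Y$ in \eqref{eq:formal} corresponds to $q-f$. Finally, the region ahead of the soliton is $\Omega_+(t)=(\xi+\lambda\ell,\infty)$ on $\R$ and $\Omega_+(t)=(\xi+\lambda\ell,\frac14)$ on $\T$.

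Our estimates are derived under the following conditions.
\begin{itemize}
\item[\textbf{C1}] \textit{The decomposition \eqref{eq:dec}--\eqref{eq:orth} exists on $[s_0,S]$, where it satisfies $M^{-1}\le s\lambda^{1/2}\le M$ and $|q|\le M$ for a given $M\ge2$.}
\item[\textbf{C2}] \textit{On $[s_0,S]$, we have $|\xi|\le\frac1{100}$ and}
\[
\|z\|_{L^2_a}\le s^{-1+\delta},\quad\|v_y\|_{L^2}\le s^{-1/2+\delta},\quad\|u_x\|_{L^2(\Omega_+)}\le s_0^{1/2+\delta},\quad\|u\|_{L^\infty(\Omega_+)}\le K+1 .
\]
\end{itemize}
From now on, the constants in $\lesssim$ and $O(\cdot)$ depend only on $K$ and $M$, and $\eps$ is small in terms of $K$ and $M$. In particular, they depend neither on $S$ nor on a lower bound for $\nu$. Condition C1 implies
\begin{equation}\label{eq:times}
t=\int_{s_0}^s\lambda^3\d s'\lesssim s_0^{-5},\qquad\int_0^t\lambda^{-2}\d t'=\int_{s_0}^s\lambda\d s'\lesssim s_0^{-1}.
\end{equation}

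\begin{lemma}\label{lem:init}
Assuming S1, the decomposition exists at $t=0$, with $\lambda=\eps(1+O(s_0^{-1}))$ and $\xi=O(\eps s_0^{-1})$. At this time, we have
\[
\|z\|_{L^2_a}+\|v_y\|_{L^2}+\|u-g\|_{L^\infty(\Omega_+)}\lesssim s_0^{-1},\qquad\|u_x\|_{L^2(\Omega_+)}\lesssim s_0^{1/2},
\]
and $q=q_0+O(s_0^{-1/2})$, where $q_0=\frac4m\kappa\|Q\|_{L^2}^2+8g(0)$.
\end{lemma}

\begin{proof}
The first claim holds because $\eps^{1/2}u(0,\eps y)=Q(y)+O(s_0^{-1})$ on bounded sets. It gives
\begin{equation}\label{eq:v0}
v=v_1+\lambda^{1/2}g(\xi+\lambda y),\qquad v_1=\kappa\eps^{1/2}Q+\log(\tfrac\lambda\eps)\Lambda Q+\tfrac\xi\eps Q'+O(s_0^{-2}e^{-|y|/2}).
\end{equation}
The expansion may be differentiated once, and on $\T$ it holds up to an error that is exponentially small in $1/\eps$. By S1, we have $|g(\xi+\lambda y)-g(0)|\lesssim s_0^{-1/2}(1+|y|)^{1/2}$. Hence $h=\lambda^{1/2}g(0)+O(s_0^{-3/2+\delta})$, and on $\Sigma$ we find
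\[
|v-hR|\lesssim s_0^{-1}e^{-|y|/2}+s_0^{-3/2+\delta}.
\]
The bounds now follow from \eqref{eq:edges}, \eqref{eq:v0} and $e^{-\ell/2}=s_0^{-16}$. Since $\Lambda Q$ and $Q'$ are orthogonal to $Q$, we also obtain $N=\lambda^{1/2}\big(\kappa\|Q\|^2_{L^2}+2mg(0)+O(s_0^{-1/2})\big)$.
\end{proof}

\subsection*{Modulation equations}

\begin{lemma}\label{lem:basic}
Assuming S1, C1 and C2, the following bounds hold on $[s_0,S]$:
\begin{enumerate}
\item $\|v\|_{H^1}\lesssim1$ and $\|v\|_{L^\infty}\lesssim s^{-1/4+\delta}$;
\item $|h|\lesssim s^{-1}$ and $\|v-hR\|_{H^1(\ell,2\ell)}\lesssim s^{-3/2+2\delta}$;
\item $\|e^{ay}v\|_{L^2(\Sigma)}+\|v\|_{\loc}\lesssim s^{-1+\delta}$;
\item $|b-\la\cA v,\rho_1\ra|+|\theta+\la\cA v,\rho_2\ra|\lesssim s^{-2+2\delta}$, and hence $|b|+|\theta|\lesssim s^{-1+\delta}$;
\item $|h_s|\lesssim s^{-3/2+\delta}$ and $|\xi|\lesssim s_0^{-1}$.
\end{enumerate}
\end{lemma}

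\begin{proof}
Item 1 follows from \eqref{eq:diss}, C2 and $\|v\|_{L^\infty}^2\lesssim\|v\|_{L^2}\|v_y\|_{L^2}+\lambda\|v\|_{L^2}^2$. On $(\ell,2\ell)$, condition C2 gives
\begin{equation}\label{eq:rightedge}
|w|\lesssim s^{-1},\qquad\|w_y\|_{L^2(\ell,2\ell)}\le\lambda s_0^{1/2+\delta}\lesssim s^{-3/2+\delta}.
\end{equation}
On this interval, $Q$ and $R-1$ are $O(s^{-16})$ in $H^1$. Item 2 thus follows from Poincar\'e's inequality for $w-h$.

For item 3, we use $v=z+hR$ on $[-400\ell,\ell]$, item 2 on $[\ell,2\ell]$, and item 1 elsewhere, each time together with \eqref{eq:edges}.

Differentiating \eqref{eq:orth} yields
\[
b\la\Lambda(Q+v),\rho_j\ra-\theta\la Q'+v_y,\rho_j\ra=\la\cA v,\rho_j\ra+\la F,\rho_j'\ra+\nu\lambda\la w,\rho_j''\ra .
\]
All derivatives can be moved onto $\rho_j$, and $|F|\lesssim v^2$. Item 4 is therefore a consequence of item 3.

Finally, $h_s=\int(w_s+\ell_sw_y)(s,\ell+y)\rho_0(y)\d y$. We insert \eqref{eq:w}, integrate by parts and apply \eqref{eq:rightedge} to bound $h_s$. The bound on $\xi$ follows from $\xi_s=\lambda(1+\theta)$ and \eqref{eq:times}.
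\end{proof}

\section{Linear stability on weighted spaces}\label{sec:lin}

Here we obtain the counterpart at the critical power of the estimate in \cite{PW}. The generalized kernel is larger than for the KdV equation, because of the chain $P\mapsto\Lambda Q\mapsto-2Q'\mapsto0$.

\begin{proposition}\label{prop:lin}
The operator $\cA$ generates a $C_0$-semigroup on $L^2_a$. There are $\beta>0$ and a bounded projection $\Pi$ on $L^2_a$ that commutes with the semigroup and has kernel $\operatorname{span}\{Q',\Lambda Q,P\}$, such that
\[
\|e^{t\cA}\Pi\phi\|_{L^2_a}\lesssim e^{-\beta t}\min\big\{\|\phi\|_{L^2_a},\,t^{-1/2}\|\phi\|_{H^{-1}_a}\big\}
\]
for all $t>0$ and $\phi\in L^2_a$.
\end{proposition}

We first locate the eigenvalues. The passage to the dual function $\cL\phi$ and the identity \eqref{eq:virial} are due to Martel \cite{Martel}.

\begin{lemma}\label{lem:eig}
The only eigenvalue of $\cA$ on $L^2_a$ with nonnegative real part is zero. The generalized kernel is spanned by $Q'$, $\Lambda Q$ and $P$.
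\end{lemma}

\begin{proof}
Let $\cA\phi=\zeta\phi$ with $\phi\in L^2_a$ and $\re\zeta\ge0$. The coefficients of this ODE converge exponentially as $|y|\to\infty$, so the asymptotics of $\phi$ are governed by the roots of $k-k^3=\zeta$. For $0<\alpha<1$ and $k=-\alpha+i\mu$, we have
\begin{equation}\label{eq:symbol}
\re(k-k^3)=-\alpha+\alpha^3-3\alpha\mu^2<0 .
\end{equation}
There are thus no roots with $-1<\re k<0$. An imaginary root $k=i\mu$ occurs only if $\zeta=i(\mu+\mu^3)$, and it is then unique and simple. Consequently, $\phi$ decays exponentially at $+\infty$, while at $-\infty$ it equals $ce^{i\mu y}$ up to exponentially small terms. Here $c=0$ if $\re\zeta>0$. Both statements may be differentiated.

Suppose that $\zeta\ne0$ and set $\psi=\cL\phi$, so that $\psi'=\zeta\phi$ and $\cL\psi'=\zeta\psi$. It suffices to show that $\psi$ is a multiple of $Q$. Indeed, then $\zeta\psi=\cL\psi'=0$, and hence $\phi=0$. Integrating $\psi'\bar\psi=\zeta\phi\,\cL\bar\phi$ over $(y_0,\infty)$ gives
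\begin{equation}\label{eq:eflux}
-\tfrac12|\psi(y_0)|^2=\re\zeta\int_{y_0}^\infty|\phi'|^2+(1-5Q^4)|\phi|^2\d y+\re\big(\zeta\phi\bar\phi'\big)(y_0).
\end{equation}

If $\re\zeta>0$, letting $y_0\to-\infty$ shows that $\int\bar\phi\,\cL\phi=0$. Moreover, $\zeta\la\phi,Q\ra=-\la\phi,\cL Q'\ra=0$. The quadratic form of $\cL$ is nonnegative on $\{Q\}^\perp$ by \cite{W85}. Thus $\phi$ minimizes it there, and $\psi=\cL\phi$ is a multiple of $Q$.

If $\re\zeta=0$, the same limit gives $-\frac12(1+\mu^2)^2|c|^2=\mu^2(1+\mu^2)|c|^2$. Hence $c=0$, and $\psi$ decays exponentially at both ends. Write $G=\sech^2(2y)$ and $\Theta=-Q'/Q=\tanh(2y)$, so that $Q^4=3G$, $\Theta'=2G$, $G'=-4G\Theta$ and $\Theta^2=1-G$. Integration by parts yields
\begin{equation}\label{eq:virial}
0=\re\int(\cL\psi')\bar\psi\,\Theta=-3\int G\big(|\psi'|^2+(5-7G)|\psi|^2\big)=-3\int G|\psi'+\Theta\psi|^2 .
\end{equation}
Again, $\psi$ is a multiple of $Q$.

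If $\zeta=0$, the decay at $+\infty$ forces $\cL\phi=0$, and $\phi$ is a multiple of $Q'$. The generalized kernel therefore consists of a single Jordan chain. If its length exceeded three, there would be an element $\phi$ with $\cA\phi-P\in\operatorname{span}\{Q',\Lambda Q\}$. Pairing with $Q$ would give $\la P,Q\ra=0$, which contradicts \eqref{eq:PR}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
We split $\cA=\cA_0+\mathcal B$, with $\cA_0=-\partial_y^3+\partial_y$ and $\mathcal B=-5\partial_y(Q^4\,\cdot)$. By \eqref{eq:symbol} with $\alpha=a$, the Fourier transform shows that
\[
\|e^{t\cA_0}\phi\|_{L^2_a}\lesssim(1+t^{-j/2})e^{-(a-a^3)t}\|\phi\|_{H^{-j}_a},\qquad0\le j\le\tfrac32 .
\]
The operator $\mathcal B$ is bounded from $L^2_a$ to $H^{-1}_a$. The Volterra equation
\[
e^{t\cA}=e^{t\cA_0}+\int_0^te^{(t-t')\cA_0}\mathcal Be^{t'\cA}\d t'
\]
thus defines the semigroup, and gives $\|e^{t\cA}\phi\|_{L^2_a}\lesssim t^{-1/2}\|\phi\|_{H^{-1}_a}$ for $t\le1$. Since $\mathcal B$ is compact from $L^2_a$ to $H^{-3/2}_a$, the integral is a compact operator, and the semigroup is quasi-compact.

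For such a semigroup, the spectrum of the generator in $\{\re\zeta\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Theorem V.3.7]{EN}. Let $\Pi$ be the projection onto that subspace. Lemma \ref{lem:eig} identifies its kernel. The smoothing bound for $t>1$ follows from $e^{t\cA}\Pi=e^{(t-1)\cA}\Pi e^{\cA}$.
\end{proof}

\section{Long-time control}\label{sec:weighted}

In this section, we show that near the soliton the remainder is determined by the two scalars $q$ and $f$. This leads to the equations behind \eqref{eq:formal}. Errors are measured by
\[
\eta(s)=e^{-\beta(s-s_0)/2}+s^{-1/5},
\]
which satisfies
\begin{equation}\label{eq:eta}
\int_{s_0}^\infty s^{-1}\eta\d s\lesssim s_0^{-1/5},\qquad\int_{s_0}^s\eta\d s'\lesssim s^{4/5}.
\end{equation}

\begin{proposition}[Long-time control]\label{prop:weighted}
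Assuming S1, C1 and C2, we have
\begin{equation}\label{eq:zimproved}
\|z\|_{L^2_a}+\|v\|_{\loc}+|b|+|\theta|\lesssim s^{-1}
\end{equation}
on $[s_0,S]$, together with
\begin{align}
(\lambda^{-1/2})_s&=\frac{q-2f}{2m}+O(\eta),\label{eq:lam}\\
q_s&=-\frac{3\lambda^{1/2}}{2m}\Big((q-f)^2-f^2+A_\nu^2\Big)+O(s^{-1}\eta).\label{eq:q}
\end{align}
\end{proposition}

As a preparation, we check that the dilation term and the edges of the window act as small forcing terms.

\begin{lemma}\label{lem:forcing}
Assuming S1, C1 and C2, we have $z_s=\cA z-b\Lambda Q+\theta Q'+H$, where $\|H\|_{H^{-1}_a}\lesssim s^{-6/5}$.
\end{lemma}

\begin{proof}
Write $\tilde v=v-hR$. From \eqref{eq:v} and $\cA R=0$, we find $H=H_1+H_2$ with
\begin{align*}
H_1&=\chi\big(-h_sR-b\Lambda v+\theta v_y-F_y+\nu\lambda w_{yy}\big),\\
H_2&=(1-\chi)(b\Lambda Q-\theta Q')+3\partial_y(\chi_y\tilde v_y)+\big(\chi_s+\chi_{yyy}-(1-5Q^4)\chi_y\big)\tilde v .
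\end{align*}
We use $\|\chi\phi_y\|_{H^{-1}_a}\lesssim\|e^{ay}\phi\|_{L^2(\Sigma)}$, Lemma \ref{lem:basic} and \eqref{eq:edges}. As $\Lambda v=\partial_y(yv)-\frac12v$ and $|y|\lesssim\log s$ on $\Sigma$, we obtain
\begin{align*}
\|H_1\|_{H^{-1}_a}&\lesssim s^\delta|h_s|+\big(|b|\log s+|\theta|+\|v\|_{L^\infty}\big)\|e^{ay}v\|_{L^2(\Sigma)}+s^\delta\lambda\|w_y\|_{L^2}\\
&\lesssim s^{-5/4+2\delta}.
\end{align*}
The first term of $H_2$ is $O(s^{-16})$ in $L^2_a$. The others are supported in $[\ell,2\ell]\cup[-401\ell,-400\ell]$, so that
\[
\|H_2\|_{H^{-1}_a}\lesssim s^{-16}+s^\delta\|\tilde v\|_{H^1(\ell,2\ell)}+s^{-2}\|\tilde v\|_{H^1(\Sigma)}\lesssim s^{-3/2+3\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
The projection $\Pi$ annihilates $\Lambda Q$ and $Q'$. Duhamel's formula, Proposition \ref{prop:lin}, and Lemmas \ref{lem:init} and \ref{lem:forcing} therefore give
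\[
\|\Pi z(s)\|_{L^2_a}\lesssim s_0^{-1}e^{-\beta(s-s_0)}+\int_{s_0}^s\frac{e^{-\beta(s-\sigma)}}{(s-\sigma)^{1/2}}\sigma^{-6/5}\d\sigma\lesssim s^{-1}\eta .
\]
Write $z=c_1\Lambda Q+c_2Q'+c_3P+\Pi z$. Since $\la z,\rho_j\ra=0$, we have $c_j=-\la\Pi z,\rho_j\ra$ for $j=1,2$. To identify $c_3$, we introduce
\[
p=\tfrac1m\lambda^{1/2}(q-2f)=O(s^{-1}),\qquad V=pP+hR,
\]
which ensures that $\la V,Q\ra=N$. Then $\la z,Q\ra=N-h\la R,\chi Q\ra=\frac14m^2p+O(s^{-16})$, so $c_3=p+O(s^{-1}\eta)$. Since $v-V=z-pP$ for $|y|\le\ell$, we arrive at
\begin{equation}\label{eq:slave}
\|z-pP\|_{L^2_a}+\|v-V\|_{\loc}\lesssim s^{-1}\eta .
\end{equation}
In view of $\cA V=p\Lambda Q$, item 4 of Lemma \ref{lem:basic} now yields
\begin{equation}\label{eq:bp}
|b-p|+|\theta|\lesssim s^{-1}\eta .
\end{equation}
This proves \eqref{eq:zimproved}. It also proves \eqref{eq:lam}, because $(\lambda^{-1/2})_s=\frac12b\lambda^{-1/2}$.

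Next, we pair \eqref{eq:v} with $\chi Q$ and move all derivatives onto this function. The cut-off contributes $O(s^{-8})$. Using $\cL Q'=0$ and the skew-symmetry of $\Lambda$, we obtain
\[
N_s=b\la v,\Lambda Q\ra-\theta\la v,Q'\ra+\la F,Q'\ra-\nu\lambda\|Q'\|_{L^2}^2+O(s^{-3}).
\]
Here $\la F,Q'\ra=10\la Q^3Q',v^2\ra+O(\|v\|_{L^\infty}\|v\|_{\loc}^2)$. By \eqref{eq:slave}, \eqref{eq:bp} and Lemma \ref{lem:flux},
\[
N_s=-2pN-\nu\lambda\|Q'\|_{L^2}^2+O(s^{-2}\eta).
\]
Recalling \eqref{eq:const}, we conclude that
\[
q_s=\tfrac4m\lambda^{-1/2}\big(N_s+\tfrac12bN\big)=-\tfrac32pq-\tfrac{3}{2m}\lambda^{1/2}A_\nu^2+O(s^{-1}\eta),
\]
which is \eqref{eq:q}.
\end{proof}

\section{Energy evolution}\label{sec:energy}

We now turn to the unweighted norm in C2. Viscosity can increase the Hamiltonian, but we show that it does so slowly compared to $\lambda^{-2}$.

\begin{proposition}\label{prop:energy}
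Assuming S1, C1 and C2, we have $\|v_y\|_{L^2}\lesssim s^{-1/2}$, and hence $\|v\|_{L^\infty}\lesssim s^{-1/4}$, on $[s_0,S]$.
\end{proposition}

We need two balance laws. For a smooth weight $\varphi(t,x)\ge0$ that is bounded along with its derivatives, integration by parts gives
\begin{equation}\label{eq:locmass}
\partial_t\int u^2\varphi\le\int\big(\tfrac53u^6-3u_x^2\big)\varphi_x+\int u^2(\varphi_t+\varphi_{xxx}+\nu\varphi_{xx}).
\end{equation}
Writing $e=\frac12u_x^2-\frac16u^6$ and using $-u_{xx}(u_{xx}+u^5)\le\frac14u^{10}$, we similarly find
\begin{equation}\label{eq:locenergy}
\begin{aligned}
\partial_t\int e\varphi\le{}&-\int\big(\tfrac12(u_{xx}+u^5)^2+u_{xx}^2\big)\varphi_x+\int e\varphi_t\\
&+\int u_x^2\big(\tfrac12\varphi_{xxx}+\tfrac\nu2\varphi_{xx}+5u^4\varphi_x\big)+\tfrac\nu4\int u^{10}\varphi .
\end{aligned}
\end{equation}
The mass of $v$ need not be small, so we first show that it is spread out.

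\begin{lemma}\label{lem:six}
Assuming S1, C1 and C2, we have $\int v^6\d y\lesssim\lambda^2+s_0^{-1}\|v_y\|_{L^2}^2$ on $[s_0,S]$.
\end{lemma}

\begin{proof}
Set $r=s_0^{-1/2}$. Given an interval in $\Omega$ of length at most $2r$, pick a cut-off $\varphi(x)\in[0,1]$ that equals one on it, has support of length $O(r)$, and satisfies $|\partial_x^j\varphi|\lesssim r^{-j}$. By \eqref{eq:locmass}, we have $\partial_t\int u^2\varphi\lesssim r^{-1}\lambda^{-2}$. Hence $\int u^2\varphi$ grows by at most $O(r)$, in view of \eqref{eq:times}. On the other hand, $|\xi|+\lambda+\|v\|_{\loc}\lesssim s_0^{-1}$ implies
\[
\int u^2\varphi\d x=\varphi(0)\|Q\|_{L^2}^2+\int v^2\varphi(\xi+\lambda y)\d y+O(r).
\]
The last integral is $O(r)$ at $t=0$ by \eqref{eq:v0}, and therefore remains so.

We now divide $I$ into intervals $I_j$ with lengths between $r/\lambda$ and $2r/\lambda$. On each of them, we have $\|v\|_{L^2(I_j)}^2\lesssim r$, and thus $\|v\|_{L^\infty(I_j)}^4\lesssim\lambda^2+r\|v_y\|_{L^2(I_j)}^2$. It remains to multiply by $\|v\|^2_{L^2(I_j)}$ and to sum over $j$.
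\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We expand $\cH$ around $Q$, using $\cH[Q]=0$, the bound $|(Q+v)^6-Q^6|\lesssim Q^5|v|+v^6$, and an integration by parts in $\int Q'v_y$. Together with \eqref{eq:zimproved} and Lemma \ref{lem:six}, this gives
\begin{equation}\label{eq:Hexp}
\lambda^2\cH[u]=\big(\tfrac12+O(s_0^{-1})\big)\|v_y\|_{L^2}^2+O(s^{-1}).
\end{equation}
In particular, $\cH[u(0)]\lesssim s_0^3$ by Lemma \ref{lem:init}. Taking $\varphi=1$ in \eqref{eq:locenergy} shows that
\[
\partial_s\cH[u]\le\tfrac\nu4\lambda^{-1}\int w^{10}\d y\lesssim s^2 .
\]
Hence $\cH[u]\lesssim s^3$, and the result follows from \eqref{eq:Hexp}.
\end{proof}

The same energy inequality gives global existence below the mass of the soliton.

\begin{lemma}\label{lem:global}
An $H^1$-solution of \eqref{eq:main} with $\|u(t_1)\|_{L^2}<\|Q\|_{L^2}$ for some $t_1\ge0$ is global.
\end{lemma}

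\begin{proof}
For every $c>3\|Q\|_{L^2}^{-4}$, there is a constant $C$ such that
\[
\|u\|_{L^6}^6\le c\|u\|_{L^2}^4\|u_x\|_{L^2}^2+C\|u\|_{L^2}^6;
\]
see \cite{W83} for $\R$ and \cite{LRS} for $\T$. By \eqref{eq:diss}, we therefore have $\|u\|_{H^1}^2\le C_1(\cH[u]+C_1)$ for $t\ge t_1$, where $C_1$ depends on the solution. Consequently,
\[
\partial_t\cH[u]\le\tfrac\nu4\|u\|_{L^\infty}^8\|u\|_{L^2}^2\le C_2\|u\|_{H^1}^2(\cH[u]+C_1).
\]
Since $\|u\|_{H^1}^2$ is integrable on bounded time intervals by \eqref{eq:diss}, Gr\"onwall's inequality and Lemma \ref{lem:lwp} complete the proof.
\end{proof}

\section{Control of the background}\label{sec:ahead}

It remains to treat the bounds in C2 that concern $\Omega_+$. The soliton outruns its own radiation, so the background that it meets is essentially the initial one.

\begin{proposition}\label{prop:ahead}
Assuming S1, C1 and C2, the set $\Omega_+(t)$ decreases with $t$, and $\|u_x\|_{L^2(\Omega_+)}\lesssim s_0^{1/2}$ on $[s_0,S]$. For times $t\le t'$ in this range and $x\in\Omega_+(t')$, we have
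\begin{equation}\label{eq:holder}
|u(t',x)-u(t,x)|\lesssim s_0^{1/2}(t'-t)^{1/6}.
\end{equation}
In particular,
\begin{equation}\label{eq:f}
\|u-g\|_{L^\infty(\Omega_+)}+|f-g(\xi)|\lesssim s_0^{-1/3}.
\end{equation}
\end{proposition}

On the circle, high frequencies can travel around and meet the soliton from the front. The next result shows that their effect is harmless.

\begin{lemma}[See Appendix \ref{app:torus}]\label{lem:far}
Assume S1, C1 and C2 with $\Omega=\T$, and write $J=[\frac15,\frac45]$. Then $\|u\|_{H^1(J)}+\lambda\|u_{xx}\|_{L^2(J)}\lesssim1$ on $[s_0,S]$.
\end{lemma}

We use the increasing function $\omega(y)=(1+e^{-y/2})^{-1}$, which satisfies $|\omega''|\le\frac12\omega'$ and $|\omega'''|\le\frac14\omega'$. Its derivative is comparable to $e^{-|y|/2}$. On $\R$, we set $\psi=1$. On $\T$, we let $\psi(x)\in[0,1]$ be a smooth cut-off that equals one for $|x|\le\frac14$ and is supported in $|x|<\frac13$.

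\begin{proof}[Proof of Proposition \ref{prop:ahead}]
The first claim follows from $\partial_s(\xi+\lambda\ell)=\lambda(1+\theta-b\ell+\ell_s)>0$. For the second, we study
\[
\cE=\int e\varphi\d x,\qquad\varphi=\omega(y-\ell)\psi(x),\qquad y=(x-\xi)/\lambda .
\]
In this proof, $\omega$ and its derivatives are evaluated at $y-\ell$.

We begin with the sextic terms. Divide $\Gamma=[\ell/2,2\ell]$ into intervals $I_j$ with lengths in $[1,2]$. By \eqref{eq:rightedge} and \eqref{eq:zimproved}, we have $\|w\|_{L^2(I_j)}\lesssim s^{-1}$, and so
\begin{equation}\label{eq:sixloc}
\int_{I_j}w^6\lesssim\|w\|_{L^2(I_j)}^4\|w\|_{H^1(I_j)}^2\lesssim s^{-4}\|w_y\|^2_{L^2(I_j)}+s^{-6}.
\end{equation}
To the left of $\Gamma$, we have $\varphi\le s^{-8}$. To the right of $\Gamma$, we have $|w|\lesssim s^{-1}$ on the support of $\varphi$, by C2 and Lemma \ref{lem:far}. Since $\|w\|_{H^1}\lesssim1$, it follows that
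\begin{equation}\label{eq:sixphi}
\int(w^6+w^{10})\varphi\d y\lesssim s^{-4},\qquad\text{and hence}\qquad\int u^6\varphi\d x\lesssim1 .
\end{equation}

We now apply \eqref{eq:locenergy}. The terms in which $\psi$ is differentiated are supported in $J$, where the derivatives of $\omega$ are exponentially small in $s$. They are $O(\lambda^{-2})$ by Lemma \ref{lem:far}. The rest of the first integral in \eqref{eq:locenergy} has a favourable sign. After rescaling and using \eqref{eq:sixphi}, we obtain $\lambda^2\cE_s\le\int\Phi\psi\d y+O(s^{-6})$, where
\[
\Phi=w_y^2\big(\tfrac12\omega'''+\tfrac12\nu\lambda\omega''+5w^4\omega'\big)-(1+\theta-by+\ell_s)\big(\tfrac12w_y^2-\tfrac16w^6\big)\omega' .
\]
Outside $\Gamma$, we have $(1+|y|)\omega'\lesssim s^{-7}$, so this region contributes $O(s^{-7})$. On $\Gamma$, the quantities $w$, $\theta$, $by$ and $\ell_s$ are small, whence $\Phi\le(-\frac14w_y^2+w^6)\omega'$. By \eqref{eq:sixloc}, the integral over $\Gamma$ is at most $O(s^{-6})$. We conclude that $\cE_s\lesssim s^{-2}$.

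At $t=0$, \eqref{eq:v0} gives $\cE\lesssim\|g_x\|_{L^2}^2+\lambda^{-2}e^{-\ell/2}\lesssim s_0$. Hence $\cE\lesssim s_0$ on $[s_0,S]$. Since $\varphi\ge\frac12$ on $\Omega_+$, the bound on $\|u_x\|_{L^2(\Omega_+)}$ follows from \eqref{eq:sixphi}.

To prove \eqref{eq:holder}, set $d=(t'-t)^{1/3}$ and pick an interval of length $d$ in $\Omega_+(t')$ that contains $x$. Let $\bar u$ be the average of $u$ against a rescaled copy of $\rho_0$ on this interval. At all times in $[t,t']$, the bound just proved and \eqref{eq:main} give
\[
|u(\cdot,x)-\bar u|\lesssim s_0^{1/2}d^{1/2},\qquad|\partial_t\bar u|\lesssim s_0^{1/2}d^{-5/2}.
\]
This yields \eqref{eq:holder}. The first part of \eqref{eq:f} then follows from \eqref{eq:times} and Lemma \ref{lem:init}. For the second part, note that $f$ is an average of $u$ over points $x\in\Omega_+$ with $|x-\xi|\lesssim\lambda\ell$. At such points, $|g(x)-g(\xi)|\lesssim(s_0\lambda\ell)^{1/2}\lesssim s_0^{-1/3}$.
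\end{proof}

\section{Proof of main results}\label{sec:proof}

We first combine the preceding sections to remove condition C2. What remains is a problem about ordinary differential equations. Below, $o(1)$ denotes a quantity that tends to zero with $\eps$, uniformly in time.

\begin{lemma}\label{lem:close}
Assuming S1, condition C1 implies C2. If C1 holds on $[s_0,S']$ for all $S'<S$, where $S<\infty$, then the solution and its decomposition extend beyond $S$.
\end{lemma}

\begin{proof}
The inequalities in C2 hold strictly at $s_0$ by Lemma \ref{lem:init}. As long as they hold, item 5 of Lemma \ref{lem:basic} and Propositions \ref{prop:weighted}, \ref{prop:energy} and \ref{prop:ahead} show that they hold strictly. The first claim follows by continuity. In the situation of the second claim, $\|u\|_{H^1}\lesssim S^2$, so the solution extends by Lemma \ref{lem:lwp}. The parameters have limits at $S$ because $b$ and $\theta$ are bounded. The implicit function theorem applies there because $\|v\|_{\loc}$ is small.
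\end{proof}

\begin{lemma}[Collapse]\label{lem:collapse}
Assume S1, and let $A_\nu+K^{-1}\le A\le K$ and $q_0\ge-A$. Suppose that
\[
|g(x)+A|\le K\eps^{1/4}\qquad\text{for}\quad-K^{-1}\le\eps^{-1/2}x\le\tfrac{2m}A+K^{-1}.
\]
If $\eps$ is small in terms of $K$, then $T<\infty$, and the asymptotics in item 1 of Theorem \ref{thm:main} hold.
\end{lemma}

\begin{proof}
Set $Y=q+A$, $Y_+=q_0+2A+1$ and $D=(A^2-A_\nu^2)^{1/2}\ge K^{-1}$. We fix $M$, depending only on $K$, with $M\ge2\max\{Y_++A,\,\frac{Y_++A}{2m},\,\frac{2m}A\}$. Consider the maximal interval on which C1 holds and $\eps^{-1/2}\xi\le\frac{2m}A+K^{-1}$. Since $\xi$ increases, \eqref{eq:f} shows that $f=-A+o(1)$ there, and \eqref{eq:q} becomes
\[
Y_s=-\tfrac3{2m}\lambda^{1/2}\big(Y^2-D^2+o(1)\big)+O(s^{-1}\eta).
\]
The first term is positive for $|Y|\le D/2$ and negative for $Y\ge D+\frac12$. The second has integral $o(1)$ by \eqref{eq:eta}. As $Y(s_0)=q_0+A+o(1)$, it follows that $-o(1)\le Y\le Y_+$. Integrating \eqref{eq:lam} now gives
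\[
(1-o(1))\Big(s_0+\frac A{2m}(s-s_0)\Big)\le\lambda^{-1/2}\le(1+o(1))\Big(s_0+\frac{Y_++A}{2m}(s-s_0)\Big).
\]
The lower bound and $\xi_s=\lambda(1+\theta)$ imply $\eps^{-1/2}\xi\le\frac{2m}A+o(1)$. All inequalities that define the interval thus hold with a margin. By Lemma \ref{lem:close}, the interval is $[s_0,\infty)$.

By \eqref{eq:times}, both $t$ and $\xi$ have finite limits as $s\to\infty$. Proposition \ref{prop:energy} gives the stated decay of $v$ and shows that $\lambda\|u_x\|_{L^2}\to\|Q'\|_{L^2}$. The limit of $t$ is therefore the blow-up time $T$.

By \eqref{eq:holder} and the bound on $\|u_x\|_{L^2(\Omega_+)}$, the function $f$ has a limit $-A_T$, and $A_T=A+O(\eps^{1/6})$ by \eqref{eq:f}. Set $D_T=(A_T^2-A_\nu^2)^{1/2}$ and $\tilde Y=q+A_T$. Then \eqref{eq:q} reads
\[
\tilde Y_s=-\tfrac3{2m}\lambda^{1/2}(\tilde Y+D_T)(\tilde Y-D_T)+s^{-1}\tilde\eta(s),
\]
where $\tilde\eta(s)\to0$ as $s\to\infty$. Since $\tilde Y+D_T\ge D/2$ and $\lambda^{1/2}\ge(Ms)^{-1}$, we conclude that $\tilde Y\to D_T$. By \eqref{eq:lam}, this implies $s^{-1}\lambda^{-1/2}\to(A_T+D_T)/(2m)$. Hence
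\[
T-t=\int_s^\infty\lambda^3\d s'\sim\tfrac15s\lambda^3\sim\frac{2m}{5(A_T+D_T)}\lambda^{5/2},
\]
which proves \eqref{eq:rate}.
\end{proof}

For $|A|<A_\nu$, we write $k=(A_\nu^2-A^2)^{1/2}$ and use the variables
\[
\tau=\tfrac1m\int_{s_0}^s\lambda^{1/2}\d s',\qquad Y=q+A,\qquad\varrho=(\lambda/\eps)^{1/2},\qquad X=\eps^{-1/2}\xi,\qquad\sigma=s/s_0 .
\]
We compare them to the solution of
\begin{equation}\label{eq:limit}
\bar Y_\tau=-\tfrac32(\bar Y^2+k^2),\qquad\bar\varrho_\tau=-\tfrac12(\bar Y+A)\bar\varrho,\qquad\bar X_\tau=m\bar\varrho,\qquad\bar\sigma_\tau=m/\bar\varrho
\end{equation}
that starts at $(q_0+A,1,0,1)$. With $\alpha_0=\arctan((q_0+A)/k)$, it satisfies
\begin{equation}\label{eq:explicit}
\bar Y=-k\tan\big(\tfrac32k\tau-\alpha_0\big),\qquad\bar\varrho=e^{-A\tau/2}\bigg(\frac{\cos\alpha_0}{\cos(\frac32k\tau-\alpha_0)}\bigg)^{1/3},
\end{equation}
and it exists up to $\tau_*=(\pi+2\alpha_0)/(3k)$.

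\begin{lemma}[Rebound]\label{lem:rebound}
Assume S1 and $|A|<A_\nu$, and pick $\tau_1<\tau_*$. Suppose that
\[
|g(x)+A|\le K\eps^{1/4}\qquad\text{for}\quad-K^{-1}\le\eps^{-1/2}x\le\bar X(\tau_1)+K^{-1}.
\]
For small $\eps$, the solution exists and satisfies C1 for $0\le\tau\le\tau_1$, with $M$ independent of $\eps$. On this interval, $(Y,\varrho,X,\sigma)=(\bar Y,\bar\varrho,\bar X,\bar\sigma)+o(1)$. The statement is uniform on compact sets of admissible parameters $(\nu,A,q_0,\tau_1)$.
\end{lemma}

\begin{proof}
Note that $s\lambda^{1/2}=\sigma\varrho$. We choose $M$ so that the bounds in C1 hold in a fixed neighbourhood of the limiting trajectory on $[0,\tau_1]$. We take this neighbourhood so narrow that $|X-\bar X|<K^{-1}$ in it, and that $\varrho$ stays away from zero. As long as the solution remains there, \eqref{eq:f} gives $f=-A+o(1)$. By Proposition \ref{prop:weighted} and \eqref{eq:eta}, the vector $(Y,\varrho,X,\sigma)$ then solves \eqref{eq:limit} up to errors that are $o(1)$ in $L^1(\mathrm d\tau)$. Its initial value is $(q_0+A,1,0,1)+o(1)$. Gr\"onwall's inequality and Lemma \ref{lem:close} complete the proof.
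\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For fixed $g\in\cX$, we have $|g(x)+A|\le\|g_x\|_{L^2}|x|^{1/2}$. Hence S1 and the hypotheses on $g$ in the last two lemmas hold for a large $K$ that does not depend on $\eps$. The condition on $\kappa$ in item 1 is equivalent to $q_0>-A$. Lemma \ref{lem:collapse} therefore applies, with the same $K$ on a neighbourhood of $g$.

For item 2, note that $\bar\varrho\to\infty$ as $\tau\uparrow\tau_*$. We pick $\tau_1$ with $\bar\varrho(\tau_1)^2=2B$ and apply Lemma \ref{lem:rebound}. The claim follows from \eqref{eq:times} and $\|u_x\|_{L^2}=(\|Q'\|_{L^2}+o(1))/(\eps\varrho^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mass}]
The first statement is Lemma \ref{lem:global}. For the second, take a smooth $g$ with $g(0)<-A_\nu$ and $\|g\|_{L^2}^2<\mu^2-\|Q\|_{L^2}^2$, and take $\kappa$ large. Then $\|u(0)\|_{L^2}^2=\|Q\|_{L^2}^2+\|g\|_{L^2}^2+O(\eps^{1/2})$, and item 1 of Theorem \ref{thm:main} applies on a neighbourhood of $g$.
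\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Set $X_0=2m/A$ and let $\iota>0$ be small. We take $g(x)=-A\,G(\eps^{-1/2}x)$, where $G$ is smooth, takes values in $[0,1]$, equals one on $[-\iota,X_0+\iota]$ and is supported in $[-2\iota,X_0+2\iota]$. We choose $\kappa$ so that $q_0=-A$. Then S1 holds for all $\nu\le\frac{101}{100}\nu_c$, with $K$ independent of $\eps$ and $\nu$. Since $A_\nu^2=A^2\nu/\nu_c$, item 1 follows from Lemma \ref{lem:collapse} after increasing $K$.

For item 2, we show that the mass drops below that of $Q$. Initially,
\begin{equation}\label{eq:excess}
\begin{aligned}
\|u(0)\|_{L^2}^2-\|Q\|_{L^2}^2&=\eps^{1/2}\big(\tfrac12mq_0+A^2\|G\|_{L^2}^2+o(1)\big)\\
&\le\eps^{1/2}\big(\tfrac34A^2X_0+4\iota A^2+o(1)\big).
\end{aligned}
\end{equation}
In \eqref{eq:explicit}, we have $\alpha_0=0$, so that $\bar\varrho\ge e^{-A\tau/2}$ and $\tau_*=\pi/(3k)$. Write $n=A/k$, and note that $n\ge10$ in the range of item 2. For such $n$, we have $e^{\pi n/6}>1+n^2$, and hence
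\[
\lim_{\tau\uparrow\tau_*}\bar X(\tau)\ge X_0\big(1-e^{-\pi n/6}\big)>X_0\frac{n^2}{1+n^2}=X_0\frac{A^2}{A_\nu^2}.
\]
Let $X_1<X_0$ be the mean of the two sides of the strict inequality, and define $\tau_1$ by $\bar X(\tau_1)=X_1$. Both depend continuously on $\nu$, and neither depends on $\iota$. Lemma \ref{lem:rebound} shows that the solution exists up to the corresponding time $t_1$. Using Proposition \ref{prop:energy}, $\xi_t=\lambda^{-2}(1+\theta)$ and \eqref{eq:const}, we compute
\[
2\nu\int_0^{t_1}\|u_x\|_{L^2}^2\d t=\eps^{1/2}\big(\tfrac34A_\nu^2X_1+o(1)\big).
\]
We fix $\iota$ so that $\frac34(A_\nu^2X_1-A^2X_0)\ge5\iota A^2$ on the compact range of $\nu$, and then take $\eps$ small. By \eqref{eq:diss} and \eqref{eq:excess}, we obtain $\|u(t_1)\|_{L^2}<\|Q\|_{L^2}$. The solution is therefore global by Lemma \ref{lem:global}.
\end{proof}

\appendix

\section{Radiation on the circle}\label{app:torus}

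Here we prove Lemma \ref{lem:far}, using only the results of Sections \ref{sec:mod}--\ref{sec:energy}. We first bound many derivatives of $w$ on the whole circle, and then trade them for smallness away from the soliton.

We regard $I$ as a circle and divide it into intervals $I_n$ with lengths in $[1,2]$. For a smooth weight $\varphi(t,x)\ge0$ on $\T$ and $j\ge1$, we write
\[
Z_j[\varphi]=\int(\partial_y^jw)^2\varphi\d y=\lambda^{2j}\int(\partial_x^ju)^2\varphi\d x,\qquad\dot Z_j[\varphi]=\lambda^{2j}\partial_s\big(\lambda^{-2j}Z_j[\varphi]\big).
\]

\begin{lemma}
With $\mu_n=\|w\|^3_{W^{1,\infty}(I_n)}\|w_y\|_{L^\infty(I_n)}$, we have
\begin{equation}\label{eq:Zj}
\begin{aligned}
\dot Z_j[\varphi]\le{}&-3\int(\partial_y^{j+1}w)^2\varphi_y+\int(\partial_y^jw)^2\big(\lambda^3\varphi_t+\varphi_{yyy}+\nu\lambda\varphi_{yy}+5w^4\varphi_y\big)\\
&+C_j\sum_n\mu_n\|\varphi\|_{L^\infty(I_n)}\|w_y\|_{H^{j-1}(I_n)}^2 .
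\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We differentiate \eqref{eq:main} $j$ times, multiply by $2\varphi\,\partial_x^ju$, integrate, and rescale. The nonlinearity contributes
\[
5\int(w^4\varphi)_y(\partial_y^jw)^2-2\int\big(\partial_y^{j+1}(w^5)-5w^4\partial_y^{j+1}w\big)\varphi\,\partial_y^jw .
\]
The difference in the second integral is a sum of products $w^{5-r}\prod_{i=1}^r\partial_y^{l_i}w_y$, with $2\le r\le5$ and $\sum l_i\le j-1$. By the Gagliardo--Nirenberg inequalities on $I_n$, each product is bounded in $L^2(I_n)$ by $C_j\mu_n\|w_y\|_{H^{j-1}(I_n)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:far}]
We claim that $Z_{40}[1]\le s^2$ on $[s_0,S]$. At $s_0$, we have $\|w\|_{H^{40}}\lesssim1$ by S1. As long as the claim holds, Proposition \ref{prop:energy} and interpolation give
\[
\|v_y\|_{L^\infty}\lesssim\|v_y\|_{L^2}^{77/78}\|v_y\|_{H^{39}}^{1/78}\lesssim s^{-9/20}.
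\]
Together with $\|v\|_{L^\infty}\lesssim s^{-1/4}$, this shows that
\begin{equation}\label{eq:mun}
\mu_n\lesssim\min_{I_n}\omega'+s^{-6/5}.
\end{equation}
Here and below, $\omega$ is evaluated at $y$. The weight $\Psi=1+\omega(y)\psi(x)$ is smooth on $\T$. Since $|b|\lesssim s^{-1}$, it satisfies
\[
\Psi_y=\omega'+O(\lambda),\qquad\lambda^3|\Psi_t|+|\Psi_{yy}|+|\Psi_{yyy}|\lesssim\omega'+\lambda .
\]
Writing $U_j=\int(\partial_y^jw)^2\omega'\d y$, we deduce from \eqref{eq:Zj} and \eqref{eq:mun} that
\[
\dot Z_{40}[1]\le C\sum_{j\le40}U_j+Cs^{4/5},\qquad\dot Z_{39}[\Psi]\le-3U_{40}+C\sum_{j\le39}U_j+Cs^{4/5}.
\]
By interpolation on each $I_n$, the sum $\sum_{j\le39}U_j$ is bounded by an arbitrarily small multiple of $U_{40}$ plus a multiple of $U_0\lesssim1$. For a large constant $C'$, the quantity $Z=Z_{40}[1]+C'Z_{39}[\Psi]$ therefore satisfies
\[
\lambda^{80}\partial_s(\lambda^{-80}Z)=\dot Z_{40}[1]+C'\dot Z_{39}[\Psi]+2C'bZ_{39}[\Psi]\lesssim s^{19/20}.
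\]
In the last step, we used $Z_{39}[\Psi]\lesssim\|w\|_{L^2}^{1/20}Z_{40}[1]^{39/40}\lesssim s^{39/20}$. Since $\lambda(s)\lesssim\lambda(s')$ for $s'\le s$, integration gives $Z\lesssim s^{39/20}$. The claim follows by continuity.

Now choose closed intervals $[\frac1{10},\frac9{10}]=J_0\supset J_1\supset\dots\supset J_{36}=J$, each contained in the interior of the previous one. Let $W_i$ be the squared $H^{39-i}$-norm of $w_y$ on the rescaled image of $J_i$. We show by induction that
\[
W_i\lesssim s^{2-i/6},\qquad0\le i\le36 .
\]
The case $i=0$ has just been proved. Suppose that the bound holds for some $i\le35$, and let $\varphi(x)$ be a cut-off that equals one on $J_{i+1}$ and is supported in the interior of $J_i$. Its $y$-derivatives are $O(\lambda)$, and $\mu_n\lesssim s^{-6/5}$ on its support. For $1\le j\le39-i$, we thus find $\dot Z_j[\varphi]\lesssim s^{-6/5}W_i$ from \eqref{eq:Zj}. Moreover, $\lambda^{-2j}Z_j[\varphi]\lesssim1$ at $s_0$ by S1. Integrating and using C1, we obtain
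\[
Z_j[\varphi]\lesssim s^{-4}\Big(1+\int_{s_0}^s(s')^{24/5-i/6}\d s'\Big)\lesssim s^{2-(i+1)/6}.
\]
This completes the induction. In particular, $W_{36}\lesssim\lambda^2$. Undoing the scaling and recalling \eqref{eq:diss} gives the result.
\end{proof}

\end{document}
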